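\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
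\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frd}{\mathfrak{d}}
\newcommand{\frem}{\mathfrak{m}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frqq}{\mathfrak{q}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\Kinf}{K_\infty}

\begin{document}

\title{Every Drinfeld cuspidal eigenform lies on a Hida family}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field of characteristic $p$, let $\infty$ and $\wp$ be distinct places of $K$ and let $n\geq 2$. Let $\bT$ be the completed prime-to-$\wp$ Hecke algebra of harmonic cocycles for $\GL_n$ of a fixed tame level, all weights and all levels at $\wp$. We prove that $\bT$ is isomorphic to Hida's nearly ordinary Hecke algebra. With $\wp$-adic coefficients, $\bT$ is finite and torsion free over the Iwasawa algebra of the diagonal torus, and its classical ordinary points are Zariski dense. In particular, away from $\wp$, the Hecke eigensystem of a Drinfeld cuspform of any slope, finite or infinite, is a twist of that of an ordinary $\wp$-adic cuspform of the same tame level.
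\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime number and let $q$ be a power of $p$. For the moment, let $A=\bF_q[t]$ and $K=\bF_q(t)$. Fix a monic irreducible polynomial $\wp\in A$, a nonzero $\frn\in A$ prime to $\wp$, and an embedding $\bar K\to\bar K_\wp$. We write $S_k(\Gamma_1(\frn\wp^r))$ for the space of Drinfeld cuspforms of weight $k$ and level $\Gamma_1(\frn\wp^r)$. It carries a Hecke operator $T_Q$ for each monic irreducible $Q$, and $T_\wp$ is also written $U_\wp$.

A basic problem on these forms is to describe how their Hecke eigensystems fit into $\wp$-adic families. The existing constructions follow the elliptic case and treat eigenforms according to their slope, the valuation of the $U_\wp$-eigenvalue. In slope zero, Nicole and Rosso \cite{NR1} developed Hida theory over a non-Noetherian Iwasawa algebra. In finite positive slope, they and Hattori \cite{Hat1} constructed families which are continuous in the weight. Whether the latter families come from an Iwasawa algebra, and whether forms of infinite slope vary in families, are among the questions raised in \cite[\S1]{NR1} and \cite[\S3]{NR2}.

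Other results suggest that the ordinary part carries little information. Hattori proved that the Hecke action on the ordinary part of $S_k(\Gamma_1(t^r))$ is trivial \cite{Hat2}, and that the set of finite slope eigensystems in $S_k(\Gamma_1(\frn\wp^r))$ does not depend on $r\geq 1$ \cite{Hat3}. We show that, nevertheless, the ordinary parts of this tower in weight two account for every eigensystem of every weight and slope.

Let $E/K_\wp$ be a finite extension with ring of integers $\cO$ and maximal ideal $\frem$. By \cite{Tei}, cuspforms of weight two are invariant harmonic cocycles on the Bruhat--Tits tree. Accordingly, by a \emph{$\wp$-adic cuspform of tame level $\frn$} we mean an $\cO$-valued harmonic cocycle whose reduction modulo each power of $\frem$ is invariant under $\Gamma_1(\frn\wp^r)$ for some $r$. All Hecke operators act on such forms.

\begin{thm}\label{ThmIntroDMF}
Let $k\geq 2$ and $r\geq 1$. Let $(\lambda_Q)_Q$ be any Hecke eigensystem appearing in $S_k(\Gamma_1(\frn\wp^r))$, where $\lambda_\wp=0$ is allowed. Then, for $E$ large enough, there exist a continuous character $\chi:A_\wp^\times\to\cO^\times$, a unit $\alpha\in\cO^\times$ and a nonzero $\wp$-adic cuspform $c$ of tame level $\frn$ such that
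\[
c|U_\wp=\alpha c,\qquad c|T_Q=\chi(Q)^{-1}\lambda_Q\,c\quad\text{for all }Q\neq\wp.
\]
\end{thm}

This is deduced in \S\ref{SecFamily} from a statement on Hecke algebras which holds in every rank and over every function field. From now on, let $K$ be any global function field of characteristic $p$, let $A$ be its ring of functions regular outside a place $\infty$ and let $\wp$ be a maximal ideal of $A$. We also allow $E$ to be a finite extension of $\bQ_p$. Fix $n\geq 2$ and a tame level for $\GL_n$.

Let $\bT$ be the completed $\cO$-algebra generated by the Hecke operators \emph{away from} $\wp$ on harmonic cocycles of all levels at $\wp$. It acts on cocycles of every weight, and no condition on slopes is imposed. Let $\bT^\ord$ be the completed algebra generated on the ordinary part by the same operators together with the $U$-operators and the diamond operators at $\wp$. Our word ``ordinary'' means ``nearly ordinary'' in the sense of \cite{Hid}. The diamond operators make $\bT^\ord$ an algebra over
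\[
\Lambda=\cO[[\Theta]],\qquad \Theta=(1+\wp A_\wp)^n.
\]
Precise definitions are given in \S\ref{SecHecke}. An irreducible component of $\Spec\bT^\ord$ is called a \emph{Hida family}.

\begin{thm}\label{ThmIntroMain}
\begin{enumerate}
\item\label{MainIsom} (Theorem \ref{ThmIsom}) Restriction to the ordinary part is an isomorphism
\[
\bT\xrightarrow{\ \sim\ }\bT^\ord.
\]
\item (Theorem \ref{ThmFinite}) The $\Lambda$-algebra $\bT$ is torsion free and integral. If $E$ has characteristic $p$, then it is a finitely generated $\Lambda$-module.
\item (Theorem \ref{ThmFamily}) Every prime-to-$\wp$ eigensystem of harmonic cocycles of the given tame level, of any weight and any level at $\wp$, lies on a Hida family. Every Hida family surjects onto $\Spec\Lambda$, and its classical ordinary points are Zariski dense.
\item (Corollary \ref{CorLevelOne}) If $A=\bF_q[t]$, $\wp=(t)$ and the tame level is one, then $\bT=\Lambda$.
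\end{enumerate}
\end{thm}

Thus Hida theory describes the whole $\wp$-adic spectrum. For elliptic modular forms the corresponding statement is false. An eigenform whose $p$-adic Galois representation is irreducible at $p$ is not a twist of a point of a Hida family, and the infinite fern \cite{GM} fills a space of larger dimension than the nearly ordinary locus.

Two points on the scope of the theorems should be noted. The family through a non-ordinary eigenform interpolates its eigenvalues away from $\wp$, not its $U_\wp$-eigenvalue, and the corresponding point of $\Spec\Lambda$ need not be the weight of the form. For $n\geq3$, we work with harmonic cocycles and do not discuss their comparison with rigid analytic modular forms.

The proof of Theorem \ref{ThmIntroMain} (\ref{MainIsom}) plays the places $\wp$ and $\infty$ against each other. Let $N$ be the upper unipotent subgroup. At $\wp$, we use that harmonic cocycles are free over the group rings of the $p$-groups occurring in the tower. For diamond operators in rank two this is the key step of \cite{Hat3}; we apply it instead to subgroups of $N(K_\wp)$. It implies that an $N(K_\wp)$-invariant functional sees only the ordinary part. At $\infty$, a harmonic cocycle is a measure, which can be integrated against locally constant functions on $N(K)\backslash N(\bA)$, where $\bA$ is the adele ring. Since $K$ has characteristic $p$, every such function with $p$-power torsion values is polynomial, and hence $N(K_\wp)$ acts on it unipotently. This produces enough invariant functionals to prove injectivity. The same polynomiality gives linear relations among Hecke operators, which yield surjectivity and finiteness. No Galois representation is used.

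The paper is organized as follows. In \S\ref{SecHC} we prove the freeness in arbitrary rank, and in \S\ref{SecHecke} we define the two Hecke algebras. Integration at the cusp is studied in \S\ref{SecCusp}. We prove injectivity in \S\ref{SecFaithful}, and surjectivity and finiteness in \S\ref{SecPoly}. The consequences for eigenforms are given in \S\ref{SecFamily}.

\section{Harmonic cocycles and freeness}\label{SecHC}

Let $G=\GL_n$, with diagonal torus $T$, upper unipotent subgroup $N$ and $B=TN$. Write $\bA=\Kinf\times\bA_f$. For a finite place $v$, let $A_v$ be the ring of integers of $K_v$, with uniformizer $\varpi_v$ and residue field $\bF_v$. Put $R_s=\cO/\frem^s$. If $W'\subseteq W$ are groups of finite index, we write $\tr_{W/W'}=\sum_{w\in W/W'}w$ for the trace from $W'$-invariants to $W$-invariants. We also write ${}^gW=gWg^{-1}$.

Let $\cX$ be the Bruhat--Tits building of $\mathit{PGL}_n(\Kinf)$. For an abelian group $M$, a harmonic cocycle with values in $M$ is an $(n-1)$-chain of $\cX$ with coefficients in $M$, of arbitrary support, whose boundary is zero. These form the group
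\[
Z(M)=\Hom(H^{n-1}_c(\cX,\bZ),M).
\]
By Borel--Serre \cite[\S\S2--5]{BS}, the module $H_c^{n-1}(\cX,\bZ)$ is the Steinberg representation of $G(\Kinf)$. As a $B(\Kinf)$-module, it is the module of compactly supported locally constant $\bZ$-valued functions on $N(\Kinf)=B(\Kinf)/T(\Kinf)$. Hence we have a $B(\Kinf)$-equivariant identification
\begin{equation}\label{EqnMeasure}
Z(M)=\{M\text{-valued measures on }N(\Kinf)\}.
\end{equation}
Here a measure is a finitely additive function on compact open subsets, $N(\Kinf)$ acts by left translation, and $T(\Kinf)$ acts by conjugation.

For $n=2$, the next proposition goes back to Serre \cite[Ch.~II, \S2.9]{Ser} and Teitelbaum \cite{Tei}. For principal congruence subgroups in any rank, the homotopy equivalence in the last step of its proof is due to B\"ockle and Chinthalagiri Venkata \cite{BC}. We give a proof by Quillen's methods for posets of $p$-subgroups \cite[\S1]{Qui}.

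\begin{prop}\label{PropProj}
Let $\Gamma$ be the intersection of $G(K)$ with a compact open subgroup of $G(\bA_f)$. Suppose that every finite subgroup of $\Gamma$ is a $p$-group. Then there exist a finitely generated projective right $\bZ[\Gamma]$-module $P$ and isomorphisms
\[
Z(M)^\Gamma\simeq P\otimes_{\bZ[\Gamma]}M
\]
which are functorial in the $\Gamma$-module $M$.
\end{prop}
\begin{proof}
The group $\Gamma$ preserves the types of vertices. Thus the stabilizer $\Gamma_\sigma$ of a simplex $\sigma$ is a finite $p$-group fixing $\sigma$ pointwise. Since $\Gamma$ has finite covolume \cite{Har}, only finitely many orbits of simplices have stabilizers of a given order.

For a finite subgroup $H\subseteq\Gamma$, the fixed subcomplex $\cX^H$ is nonempty and convex, hence contractible. Let $\cX^{>H}$ be the subcomplex of simplices with $\Gamma_\sigma\supsetneq H$, and let $D(H)$ be the chain complex of the pair $(\cX^H,\cX^{>H})$. It consists of free modules of finite rank over the group ring of $W_H=N_\Gamma(H)/H$, where $N_\Gamma(H)$ is the normalizer.

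Let $\cU_H$ be the poset of $p$-subgroups of $\Gamma$, finite or not, which strictly contain $H$. Let $\cS_H$ be the subposet of finite ones. Every $p$-subgroup of $G(K)$ is conjugate into $N(K)$ by Kolchin's theorem, so it is nilpotent and locally finite. We apply Quillen's fiber lemma to the map $\sigma\mapsto\Gamma_\sigma$, whose fibers are the $\cX^{H'}$, and to the inclusion $\cS_H\to\cU_H$, whose fibers are directed. This gives homotopy equivalences
\[
\cX^{>H}\simeq\cS_H\simeq\cU_H.
\]

Suppose $H\neq1$ and let $V=(K^n)^H$. The unipotent radical of the stabilizer of $V$ is $\Hom_K(K^n/V,V)$, and its $H$-fixed part is a nonzero $K$-subspace. The intersection $L$ of this subspace with $\Gamma$ is an infinite normal $p$-subgroup of $N_\Gamma(H)$. For $H'\in\cU_H$, we have $N_{H'}(H)\supsetneq H$ since $H'$ is nilpotent. Therefore
\[
H'\supseteq N_{H'}(H)\subseteq N_{H'}(H)L\supseteq HL
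\]
contracts $\cU_H$. Hence $D(H)$ is acyclic, and so it is split exact over $\bZ[W_H]$.

Let $C$ be the complex of $\Gamma$-invariant chains of arbitrary support with coefficients in $M$, so that $Z(M)^\Gamma=H_{n-1}(C)$. Let $F^j\subseteq C$ be the subcomplex of chains supported on simplices with $|\Gamma_\sigma|\geq p^j$. Then
\[
F^j/F^{j+1}\simeq\bigoplus_H D(H)\otimes_{\bZ[W_H]}M^H,
\]
where $H$ runs over the conjugacy classes of stabilizers of order $p^j$. This is acyclic for $j\geq1$. Thus $F^1=\varprojlim_jF^1/F^j$ is acyclic, being the limit of a tower of acyclic complexes with surjective transition maps. We obtain
\[
Z(M)^\Gamma\simeq H_{n-1}(D(1)\otimes_{\bZ[\Gamma]}M).
\]

It remains to show that $D(1)$ is exact outside its top degree $n-1$. Then it splits, and we may take $P=H_{n-1}(D(1))$. Let $\Delta$ be the Tits building of flags in $K^n$, and consider the relation ``$L$ stabilizes $\tau$'' between $L\in\cU_1$ and simplices $\tau$ of $\Delta$. For fixed $L$, the poset of proper nonzero $L$-stable subspaces $V$ is contracted by $V\supseteq V^L\subseteq(K^n)^L$. For fixed $\tau$, let $L_\tau\neq1$ be the intersection of $\Gamma$ with the unipotent radical of the stabilizer of $\tau$. The poset of those $L$ which stabilize $\tau$ is contracted by $L\subseteq LL_\tau\supseteq L_\tau$. Since all fibers of the relation are contractible, \cite[\S1]{Qui} gives $\cX^{>1}\simeq\Delta$. By the Solomon--Tits theorem, the reduced homology of $\Delta$ lies in degree $n-2$. This proves the claim.
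\end{proof}

Fix a compact open subgroup $J^\wp=\prod_{v\neq\wp,\infty}J_v$, the tame level. Let $\Sigma_0$ be the finite set of places $v\neq\wp,\infty$ with $J_v\neq G(A_v)$. For a compact open subgroup $J_\wp\subseteq G(K_\wp)$ and a $J_\wp$-module $L$, let $C(J_\wp,L)$ be the group of maps $f:G(\bA_f)\to Z(L)$ such that
\[
f(\gamma gu)=u_\wp^{-1}\gamma f(g)\qquad(\gamma\in G(K),\ u\in J^\wp J_\wp).
\]
Here $\gamma$ acts only on $\cX$, and $u_\wp$ acts only on $L$. When $n=2$ and $L$ is a determinant twist of the dual of the $(k-2)$nd symmetric power, this is the $\wp$-adic form of the space of adelic Drinfeld cuspforms of weight $k$ \cite[\S5]{Boc}.

Let $\cA_s$ be the module of $G(K)$-equivariant maps $G(\bA_f)\to Z(R_s)$ which are right invariant under some open subgroup. The group $G(\bA_f)$ acts on it by right translation. Put
\[
\pi_s=\cA_s^{J^\wp}=\varinjlim_{J_\wp}C(J_\wp,R_s).
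\]
This is a smooth representation of $G(K_\wp)$.

\begin{cor}\label{CorFree}
Let $J_\wp\subseteq G(K_\wp)$ be an open pro-$p$ subgroup.
\begin{enumerate}
\item\label{FreeExact} The functor $C(J_\wp,-)$ is the tensor product with a finitely generated projective $\bZ[J_\wp]$-module. In particular, it is exact and commutes with change of coefficients.
\item\label{FreeFree} For any open normal subgroup $J'\subseteq J_\wp$, the $R_s[J_\wp/J']$-module $\pi_s^{J'}$ is free of finite rank.
\item\label{FreeTrace} For compact open subgroups $W'\subseteq W$ of $N(K_\wp)$, the map $\tr_{W/W'}:\pi_s^{W'}\to\pi_s^W$ is surjective. If $W'$ is normal in $W$, its kernel is spanned by the elements $wf-f$ with $w\in W$ and $f\in\pi_s^{W'}$.
\end{enumerate}
\end{cor}
\begin{proof}
We have $C(J_\wp,L)=\bigoplus_gZ(L)^{\Gamma_g}$, where $g$ runs over the finite set $G(K)\backslash G(\bA_f)/J^\wp J_\wp$ and $\Gamma_g=G(K)\cap{}^g(J^\wp J_\wp)$. The group $\Gamma_g$ acts on $L$ through the embedding $\gamma\mapsto g_\wp^{-1}\gamma g_\wp$ into $J_\wp$. Hence Proposition \ref{PropProj} applies and gives (\ref{FreeExact}).

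By Shapiro's lemma, $\pi_s^{J'}\simeq C(J_\wp,R_s[J_\wp/J'])$. This is finitely generated and projective over the local ring $R_s[J_\wp/J']$, which gives (\ref{FreeFree}).

For (\ref{FreeTrace}), we may assume that $W'$ is normal. Choose an open pro-$p$ subgroup containing $W$, and let $J'$ run over its open normal subgroups with $J'\cap W\subseteq W'$. Then $\pi_s^{W'}$ is the union of the modules $\pi_s^{J'W'}$. These are free over $R_s[J'W/J'W']=R_s[W/W']$, and both assertions hold for free modules.
\end{proof}

\section{Hecke operators and the ordinary part}\label{SecHecke}

This section adapts standard constructions of Hida theory \cite{Hid,Eme}. For $1\leq i\leq n$, let $\omega_i(y)=\diag(y,\ldots,y,1,\ldots,1)$, where $y$ occurs $i$ times. For a finite place $v\notin\Sigma_0\cup\{\wp\}$, let
\[
T_{v,i}=[J_v\,\omega_i(\varpi_v)J_v].
\]
Let $\cH$ be the $\cO$-algebra generated by these operators and by any fixed finite set of mutually commuting double coset operators at places of $\Sigma_0$. We define the profinite ring
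\[
\bT=\varprojlim_{s,J_\wp}\operatorname{Im}\bigl(\cH\to\End(\pi_s^{J_\wp})\bigr).
\]
It acts on each $\pi_s$ and commutes with $G(K_\wp)$.

Let $N_0=N(A_\wp)$ and $\Theta_r=\Ker(T(A_\wp)\to T(A/\wp^r))$, so that $\Theta=\Theta_1$. For $c\geq r\geq1$, let $I_{r,c}$ be the group of elements of $G(A_\wp)$ which are upper triangular modulo $\wp^c$ and upper unipotent modulo $\wp^r$. It has the Iwahori decomposition $I_{r,c}=N_0\Theta_r\bar N_c$, where $\bar N_c$ consists of the lower unipotent matrices congruent to $1$ modulo $\wp^c$. Put $I_r=I_{r,r}$.

Let $T^+=\{\delta\in T(K_\wp)\mid{}^\delta N_0\subseteq N_0\}$. This monoid acts on $\pi_s^{N_0}=\bigcup_r\pi_s^{I_r}$ by
\[
U_\delta f=\tr_{N_0/{}^\delta N_0}(\delta f).
\]
By the Iwahori decomposition, each finite module $\pi_s^{I_r}$ is stable under this action. Put
\[
z=\diag(\varpi_\wp^{n-1},\ldots,\varpi_\wp,1),\qquad e=\lim_{m\to\infty}U_z^{m!},\qquad\pi_s^\ord=e\pi_s^{N_0}.
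\]
Every element of $(1-e)\pi_s^{N_0}$ is killed by a power of $U_z$. Since each $\delta\in T^+$ divides a power of $z$, the action $\delta\mapsto U_\delta$ on $\pi_s^\ord$ extends to the group $T(K_\wp)$. For $\delta\in T(A_\wp)$, the operator $U_\delta=\delta$ is a diamond operator. We define
\[
\bT^\ord=\varprojlim_{r,s}\operatorname{Im}\bigl(\cH[T(K_\wp)]\to\End(e\pi_s^{I_r})\bigr).
\]
It is a $\Lambda$-algebra, and restriction gives a continuous homomorphism $\bT\to\bT^\ord$.

More generally, let $L$ be a finitely generated $\cO$-module on which the monoid generated by $I_1$ and $z$ acts. An element $h$ of this monoid acts on maps $f:G(\bA_f)\to Z(L)$ by $(hf)(g)=hf(gh)$. The formulas above then define $U_z$ and $e$ on $C(I_{r,c},L)$.

\begin{lem}\label{LemControl}
We have $eC(I_{r,c},L)=eC(I_r,L)$ for all $c\geq r$. In particular, $(\pi_s^\ord)^{\Theta_r}=e\pi_s^{I_r}$.
\end{lem}
\begin{proof}
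If $f$ is fixed by $I_{r,c+1}$, then $zf$ is fixed by $I_{r,c}\cap{}^zI_{r,c+1}={}^zN_0\Theta_r\bar N_c$. The cosets of this group in $I_{r,c}$ are represented by $N_0/{}^zN_0$, so $U_zf$ is fixed by $I_{r,c}$. Since $U_z$ is bijective on the image of $e$, the lemma follows.
\end{proof}

Let $\rho$ be the $\cO$-rank of $eC(I_1,\cO)$ and put
\[
\cM=\varprojlim_r\Hom_\cO(eC(I_r,\cO),\cO)=\varprojlim_{r,s}\Hom_{R_s}(e\pi_s^{I_r},R_s).
\]

\begin{prop}\label{PropHida}
The $\Lambda$-module $\cM$ is free of rank $\rho$, and $\bT^\ord$ acts faithfully on it.
\end{prop}
\begin{proof}
Apply Corollary \ref{CorFree} (\ref{FreeFree}) to $I_r\subseteq I_{1,r}$. The direct summand $e\pi_s^{I_r}$ of $\pi_s^{I_r}$ is free over the local ring $R_s[\Theta/\Theta_r]$. Its $\Theta$-fixed part is $e\pi_s^{I_1}$, so its rank is $\rho$. The same holds for its dual. By Lemma \ref{LemControl} and Corollary \ref{CorFree} (\ref{FreeExact}), these duals are compatible with base change as $r$ and $s$ vary. Hence the limit is free of rank $\rho$. Faithfulness follows from the definition of $\bT^\ord$.
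\end{proof}

\section{Integration at the cusp}\label{SecCusp}

In this section we fix $s$. Let $\Phi$ be the module of locally constant functions $N(K)\backslash N(\bA)\to R_s$, on which $N(\bA)$ acts by right translation. Since the quotient is compact, each element of $\Phi$ is fixed by an open subgroup.

Let $W\subseteq N(\bA_f)$ be a compact open subgroup and let $f\in\cA_s^W$. By (\ref{EqnMeasure}), the measures $f(\nu)$ on the sheets $N(\Kinf)\times\{\nu W\}$, for $\nu\in N(\bA_f)/W$, form an $N(K)$-invariant measure on $N(\bA)/W$. The group $N(K)$ acts freely and properly discontinuously on this space, with compact quotient. Thus the measure descends to $N(K)\backslash N(\bA)/W$. We denote the integral of $\phi\in\Phi^W$ against it by
\[
\langle f,\phi\rangle_W\in R_s.
\]

\begin{lem}\label{LemPairing}
Let $f\in\cA_s^W$ and $\phi\in\Phi^W$.
\begin{enumerate}
\item\label{PairInj} If $\langle f,-\rangle_W=0$, then $f(1)=0$.
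\item\label{PairTrace} For an open subgroup $W'\subseteq W$, $f'\in\cA_s^{W'}$ and $\phi'\in\Phi^{W'}$, we have
\[
\langle f',\phi\rangle_{W'}=\langle\tr_{W/W'}f',\phi\rangle_W,\qquad\langle f,\phi'\rangle_{W'}=\langle f,\tr_{W/W'}\phi'\rangle_W.
\]
\item\label{PairN} For $\nu\in N(\bA_f)$, we have $\langle\nu f,\nu\phi\rangle_{{}^\nu W}=\langle f,\phi\rangle_W$.
\item\label{PairT} For $\delta\in T(K)$, we have $\langle\delta f,\psi\rangle_{{}^\delta W}=\langle f,\psi^\delta\rangle_W$ for any $\psi\in\Phi$ fixed by ${}^\delta W$, where $\psi^\delta(x)=\psi(\delta x\delta^{-1})$.
\end{enumerate}
\end{lem}
\begin{proof}
Small compact open subsets of $N(\Kinf)\times\{W\}$ inject into the quotient, and this gives (\ref{PairInj}). Under the finite covering $N(\bA)/W'\to N(\bA)/W$, the measure of $f'$ pushes forward to that of its trace, and the measure of $f$ pulls back to that of $f$. This gives (\ref{PairTrace}). Right translation by $\nu$ gives (\ref{PairN}). Finally, we have $(\delta f)(\delta\nu\delta^{-1})=f(\delta\nu)=\delta\cdot f(\nu)$, where the last $\delta$ acts on measures by conjugation. So the measure of $\delta f$ is the image of that of $f$ under conjugation by $\delta$, which gives (\ref{PairT}).
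\end{proof}

Let $V$ be an abelian group. A map $\phi$ from a coset of $V$ to an abelian group is \emph{polynomial of degree $\leq d$} if
\begin{equation}\label{EqnPoly}
\sum_{S\subseteq\{0,\ldots,d\}}(-1)^{|S|}\phi\Bigl(x+\sum_{j\in S}x_j\Bigr)=0
\end{equation}
for all $x$ in the coset and all $x_0,\ldots,x_d\in V$. Equivalently, $\phi$ is killed by $I_V^{d+1}$, where $I_V\subseteq\bZ[V]$ is the augmentation ideal. A composite of polynomial maps is polynomial, of degree at most the product of the degrees \cite[\S4]{AM}.

\begin{lem}\label{LemFinitePoly}
Let $V$ be a finite $\bF_p$-vector space. Every map $\phi:V\to R_s$ is polynomial. If $\phi$ has degree $\leq d$ and $\dim V\geq d+s$, then $\sum_{x\in V}\phi(x)=0$.
\end{lem}
\begin{proof}
The ring $R_s$ is killed by $p^s$, and $I_V$ is nilpotent modulo $p^s$. This gives the first assertion. The element $\sum_{x\in V}[x]$ is the product of the elements $\sum_{a\in\bF_p}[ay]\in(p)+I_V$, where $y$ runs over a basis of $V$. If $\dim V\geq d+s$, it therefore lies in $(p^s)+I_V^{d+1}$.
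\end{proof}

Let $\fru$ be the additive group of strictly upper triangular matrices over $\bA$. We regard $N(\bA)=1+\fru$ as a coset of $\fru$.

\begin{prop}\label{PropNilp}
Every $\phi\in\Phi$ is a polynomial map on $N(\bA)$. Moreover, $\phi$ is killed by a power of the augmentation ideal of $R_s[N(\bA)]$.
\end{prop}
\begin{proof}
The subgroup $K$ is discrete and cocompact in the $\bF_p$-vector space $\bA$. Take a compact open subgroup meeting $K$ trivially. Adding a finite subspace to it, we obtain a compact open subgroup $D$ with $\bA=K\oplus D$. Let $\mathrm{pr}:\bA\to K$ be the projection.

For $a<b$, let $E_{ab}$ be the matrix unit and consider the map
\[
N(\bA)\to N(\bA),\qquad x\mapsto(1-\mathrm{pr}(x_{ab})E_{ab})\,x.
\]
It is polynomial of degree $\leq2$ and preserves $\phi$. It moves the $(a,b)$-entry into $D$, and changes only the entries $(a,l)$ with $l\geq b$. Composing these maps in increasing order of $b-a$, we get a polynomial map which preserves $\phi$ and whose values have all entries above the diagonal in $D$. On such matrices, $\phi$ is a locally constant function on the compact group $D^{n(n-1)/2}$. It factors through a finite quotient, so it is polynomial by Lemma \ref{LemFinitePoly}. This proves the first assertion.

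Let $\cP_d$ be the module of polynomial maps $N(\bA)\to R_s$ of degree $\leq d$, and let $\cP_{-1}=0$. Right translation by $\nu\in N(\bA)$ is affine with linear part $y\mapsto y\nu$, so it preserves $\cP_d$. Taking $d$-fold differences gives an $N(\bA)$-equivariant injection
\[
\cP_d/\cP_{d-1}\to\Hom(\fru^{\otimes d},R_s),
\]
where the tensor power is taken over $\bZ$. The group $N(\bA)$ acts trivially on the graded pieces of the filtration of $\fru$ by distance from the diagonal. Hence $\Hom(\fru^{\otimes d},R_s)$ has a finite filtration with trivial action on its graded pieces. By induction the same holds for $\cP_d$, and the second assertion follows.
\end{proof}

\section{Faithfulness on the ordinary part}\label{SecFaithful}

\begin{thm}\label{ThmFaithful}
Let $\tau$ be an $R_s[G(K_\wp)]$-linear endomorphism of $\pi_s$. If $\tau(\pi_s^\ord)=0$, then $\tau=0$.
\end{thm}
\begin{proof}
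Suppose $\tau\neq0$. Then $(\tau f_0)(g)\neq0$ for some $f_0\in\pi_s$ and $g\in G(\bA_f)$. Replacing $f_0$ by $g_\wp f_0$, we may assume $g_\wp=1$. Put $W^\wp=N(\bA_f)\cap{}^gJ^\wp$ and $\Psi=\Phi^{W^\wp}$. For $\phi\in\Psi$ and a compact open subgroup $W\subseteq N(K_\wp)$ fixing $\phi$, define
\[
\ell_{\phi,W}:\pi_s^W\to R_s,\qquad f\mapsto\langle g\tau f,\phi\rangle_{W^\wp W}.
\]
For $W'\subseteq W$ and $\nu\in N(K_\wp)$, Lemma \ref{LemPairing} gives
\begin{equation}\label{EqnEll}
\ell_{\phi,W'}=\ell_{\phi,W}\circ\tr_{W/W'},\qquad\ell_{\nu\phi,{}^\nu W}(\nu f)=\ell_{\phi,W}(f).
\end{equation}
The trace is surjective by Corollary \ref{CorFree} (\ref{FreeTrace}), so the condition $\ell_{\phi,W}=0$ does not depend on $W$. The functions satisfying it form an $N(K_\wp)$-stable submodule $\Psi_0\subseteq\Psi$. Since $(g\tau f_0)(1)\neq0$, Lemma \ref{LemPairing} (\ref{PairInj}) shows $\Psi_0\neq\Psi$.

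By Proposition \ref{PropNilp}, the module $\Psi/\Psi_0$ has a nonzero $N(K_\wp)$-fixed element. Let $\phi\in\Psi$ represent it. Choose $j\geq0$ such that $W=z^jN_0z^{-j}$ fixes $\phi$. Then $\ell_{\phi,W}\neq0$.

We claim that $\ell_{\phi,W}$ kills $\Ker(\tr_{W_1/W})$ for every compact open subgroup $W_1\supseteq W$ of $N(K_\wp)$. Choose an open subgroup $W'\subseteq W$ which is normal in $W_1$. For $\nu\in W_1$ and $f'\in\pi_s^{W'}$, we have $\nu^{-1}\phi-\phi\in\Psi_0$ and therefore
\[
\ell_{\phi,W'}(\nu f')=\ell_{\nu^{-1}\phi,W'}(f')=\ell_{\phi,W'}(f').
\]
By Corollary \ref{CorFree} (\ref{FreeTrace}), it follows that $\ell_{\phi,W'}$ kills $\Ker(\tr_{W_1/W'})$. Now let $f\in\Ker(\tr_{W_1/W})$ and write $f=\tr_{W/W'}f'$. Then $\tr_{W_1/W'}f'=0$, so that $\ell_{\phi,W}(f)=\ell_{\phi,W'}(f')=0$. This proves the claim.

Consider the decomposition
\[
\pi_s^W=z^j\pi_s^\ord\oplus z^j(1-e)\pi_s^{N_0}.
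\]
The functional $\ell_{\phi,W}$ kills the first summand, because $\tau$ does. Let $f\in(1-e)\pi_s^{N_0}$, and take $m$ with $U_z^mf=0$. For $W_1=z^{j-m}N_0z^{m-j}$, we have
\[
\tr_{W_1/W}(z^jf)=z^{j-m}U_z^mf=0.
\]
By the claim, $\ell_{\phi,W}$ also kills the second summand. This contradicts $\ell_{\phi,W}\neq0$.
\end{proof}

\section{Polynomiality of Hecke operators}\label{SecPoly}

For a nonzero ideal $\frb\subseteq A$ prime to $\Sigma_0$, put
\[
T_{\frb,i}=\prod_{v\mid\frb,\ v\neq\wp}T_{v,i}^{v(\frb)}\in\cH.
\]
Note that the factor at $\wp$ is omitted. Let $\frd$ be a nonzero proper ideal of $A$ which is prime to $\wp$ and divisible by all places of $\Sigma_0$. Let $\frb\subseteq A$ be an ideal prime to $\frd\wp$. For $a\in1+\frd\frb^{-1}$, the ideal $a\frb$ is integral and prime to $\frd$, and $\omega_i(a)\in T^+$. We define
\[
h_{\frb,i}(a)=U_{\omega_i(a)}T_{a\frb,i}\in\bT^\ord.
\]
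These elements satisfy
\begin{equation}\label{EqnMult}
h_{\frb,i}(ca)=h_{A,i}(c)\,h_{\frb,i}(a)\qquad(c\in1+\frd).
\end{equation}

\begin{prop}\label{PropPoly}
For each $s$, there exist an ideal $\frd$ as above and an integer $d\geq0$ such that, for all $\frb$ and $i$, the map
\[
h_{\frb,i}:1+\frd\frb^{-1}\to\End(\pi_s^\ord)
\]
is polynomial of degree $\leq d$. If $E$ has characteristic $p$, then $\frd$ and $d$ can be chosen independently of $s$.
\end{prop}
\begin{proof}
We first choose finitely many functionals. Consider pairs $(g,\phi)$ in which $g\in G(\bA_f)$ satisfies $g_v=1$ for $v=\wp$ and for almost all $v$, and $\phi\in\Phi$ is fixed by
\[
W_g=(N(\bA_f)\cap{}^gJ^\wp)\,N_0.
\]
By weak approximation, such elements $g$ represent all of $G(K)\backslash G(\bA_f)/J^\wp I_1$. Since $\pi_s^{I_1}$ is finite, Lemma \ref{LemPairing} (\ref{PairInj}) provides finitely many pairs for which the functionals $f\mapsto\langle gf,\phi\rangle_{W_g}$ have no common kernel on $\pi_s^{I_1}$. Any nonzero $\Theta$-stable submodule of $\pi_s^\ord$ contains a nonzero $\Theta$-fixed element, which lies in $\pi_s^{I_1}$ by Lemma \ref{LemControl}. This applies to the image of an element of $\bT^\ord$. Hence it is enough to prove that
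\[
a\mapsto\langle g\,h_{\frb,i}(a)f,\phi\rangle_{W_g}
\]
has degree $\leq d$ for each of these pairs and each $f\in\pi_s^{N_0}$.

By Proposition \ref{PropNilp}, we can choose $d$ bounding the degrees of all these $\phi$. Choose $\frd$ so divisible that the following hold for all these $g$.
\begin{itemize}
\item If $v\nmid\frd\wp$, then $g_v=1$ and $[\bF_v:\bF_p]\geq d+s$.
\item If $v\mid\frd$, then $\omega_i(1+\frd A_v)\subseteq{}^{g_v}J_v$ for all $i$.
\end{itemize}
Fix a pair $(g,\phi)$ and write $W=W_g$. For $\delta\in T(\bA_f)$ with ${}^\delta W\subseteq W$, put
\[
\ell(\delta,f)=\langle\delta gf,\phi\rangle_{{}^\delta W}\qquad(f\in\pi_s^{N_0}).
\]
We claim that, for $\delta'\in T^+$ and $v\nmid\frd\wp$,
\begin{equation}\label{EqnShift}
\ell(\delta,U_{\delta'}f)=\ell(\delta\delta',f),\qquad\ell(\delta,T_{v,i}f)=\ell(\delta\omega_i(\varpi_v),f).
\end{equation}
The first equality is Lemma \ref{LemPairing} (\ref{PairTrace}). For the second, the Bruhat decomposition of the Grassmannian over $\bF_v$ gives
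\[
T_{v,i}f=\sum_\mu\tr_{N(A_v)/(N(A_v)\cap{}^\mu N(A_v))}(\mu f),
\]
where $\mu=\diag(\mu_1,\ldots,\mu_n)$ runs over the distinct permutations of $\omega_i(\varpi_v)$. By the two formulas of Lemma \ref{LemPairing} (\ref{PairTrace}), the contribution of $\mu$ to $\ell(\delta,T_{v,i}f)$ is
\[
\langle\delta\mu gf,\phi_\mu\rangle_{{}^{\delta\mu}W},\qquad\phi_\mu=\tr_{{}^{\delta\mu}W/({}^\delta W\cap{}^{\delta\mu}W)}\phi.
\]
Regard $\bF_v$ as a subfield of $A_v$. The cosets in the last trace are represented by the elements $1+\delta_vY\delta_v^{-1}$ with $Y$ in
\[
V_\mu=\bigoplus_{a<b,\ \mu_a=1,\ \mu_b=\varpi_v}\varpi_v^{-1}\bF_vE_{ab}.
\]
For $x\in N(\bA)$, the function $Y\mapsto\phi(x+x\delta_vY\delta_v^{-1})$ on $V_\mu$ has degree $\leq d$. If $\mu\neq\omega_i(\varpi_v)$, then $\dim_{\bF_p}V_\mu\geq d+s$ and Lemma \ref{LemFinitePoly} gives $\phi_\mu=0$. If $\mu=\omega_i(\varpi_v)$, then $V_\mu=0$ and $\phi_\mu=\phi$. This proves (\ref{EqnShift}).

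Let $y\in\bA_f^\times$ generate $\frb$, with $y_v=1$ for $v\mid\frd\wp$. The value $\ell(\delta,f)$ does not change when $\delta$ is multiplied by an element of $T(\bA_f)\cap{}^gJ^\wp$, since such an element fixes $gf$ and normalizes $W$. Thus (\ref{EqnShift}), the choice of $\frd$ and Lemma \ref{LemPairing} (\ref{PairT}) give
\[
\ell(1,h_{\frb,i}(a)f)=\ell(\omega_i(ay),f)=\langle\omega_i(y)gf,\phi^{\omega_i(a)}\rangle_{{}^{\omega_i(y)}W}.
\]
Conjugation by $\omega_i(a)$ multiplies the upper right $i\times(n-i)$ block of $x\in N(\bA)$ by $a$ and fixes the other entries. Hence $a\mapsto\phi^{\omega_i(a)}(x)$ has degree $\leq d$ for every $x$. The first assertion follows.

If $E$ has characteristic $p$, then $R_s$ is an $R_1$-algebra and $\pi_s=\pi_1\otimes_{R_1}R_s$. So the choice made for $s=1$ works for all $s$.
\end{proof}

\begin{thm}\label{ThmIsom}
The map $\bT\to\bT^\ord$ is an isomorphism of topological rings.
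\end{thm}
\begin{proof}
It is injective by Theorem \ref{ThmFaithful}. Since $\bT$ is compact, it remains to show that the image is dense. Fix $r$ and $s$, and let $\bar\cH$ be the image of $\cH$ in the finite ring $\End(e\pi_s^{I_r})$. We must show $U_\delta\in\bar\cH$ for all $\delta\in T(K_\wp)$.

Take $\frd$ and $d$ as in Proposition \ref{PropPoly}. Since $1+\frd$ is dense in $A_\wp$, the elements $\omega_i(b)$ with $b\in1+\frd$ generate the group $T(K_\wp)/\Theta_r$. Each $U_{\omega_i(b)}$ has finite order on $e\pi_s^{I_r}$, so it suffices to show $U_{\omega_i(b)}^{-1}\in\bar\cH$.

Some power of $\wp$ is principal. Taking a suitable power of a generator, we find $c\in1+\frd$ which generates a power of $\wp$, lies in $b\wp^rA_\wp$, and satisfies $U_{\omega_i(c)}=1$ on $e\pi_s^{I_r}$. For $S\subseteq\{0,\ldots,d\}$, put
\[
a_S=c^{d+1}+\sum_{j\in S}(bc^j-c^{d+1})\in1+\frd.
\]
On $e\pi_s^{I_r}$ we have $h_{A,i}(a_\emptyset)=1$. If $S\neq\emptyset$ and $j=\min S$, then
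\[
a_S\in bc^j+c^{j+1}A\subseteq bc^j(1+\wp^rA_\wp),
\]
and thus $U_{\omega_i(a_S)}=U_{\omega_i(b)}$. Now the relation (\ref{EqnPoly}) for $h_{A,i}$ reads
\[
1=U_{\omega_i(b)}\sum_{S\neq\emptyset}(-1)^{|S|+1}T_{a_SA,i}.
\]
The sum lies in $\bar\cH$, as required.
\end{proof}

From now on we identify $\bT$ with $\bT^\ord$. The group $\Theta$ is a countable product of copies of $\bZ_p$. Hence $\Lambda$ is an inverse limit of power series rings over $\cO$, and in particular it is a domain.

\begin{thm}\label{ThmFinite}
The $\Lambda$-algebra $\bT$ is torsion free, and each of its elements satisfies a monic equation of degree $\rho$ over $\Lambda$. If $E$ has characteristic $p$, then $\bT$ is a finitely generated $\Lambda$-module.
\end{thm}
\begin{proof}
By Proposition \ref{PropHida}, the ring $\bT$ is a $\Lambda$-subalgebra of $M_\rho(\Lambda)$. This gives the first assertion. Since $\Lambda$ is not Noetherian, the second needs a further argument. It is enough to find a dense finitely generated $\Lambda$-subalgebra. Indeed, such a subalgebra is a finite $\Lambda$-module by integrality, so it is compact and equals $\bT$.

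Choose $\frd$ and $d$ which work for all $s$ in Proposition \ref{PropPoly}. Then each $h_{\frb,i}$ is polynomial of degree $\leq d$ as a map into $\bT$. Fix $\frb$ and $i$, and put $\fra=\frd\frb^{-1}$. We claim that the values of $h_{\frb,i}$ lie in a finitely generated subring.

For the nonempty subsets $S\subseteq\{0,\ldots,d\}$, choose pairwise coprime nonunits $c_S\in1+\frd$. Let $\Omega\subseteq\fra$ be a set of representatives of the finite group
\[
\fra\Big/\Bigl(\prod_Sc_S\Bigr)\fra\simeq\prod_S\fra/c_S\fra.
\]
Given $a\in1+\fra$, choose $x_0,\ldots,x_d\in\Omega$ such that, for every $S$,
\[
x_j\equiv c_S-a\bmod c_S\fra\quad\text{if }j=\min S,\qquad x_j\equiv0\bmod c_S\fra\quad\text{otherwise}.
\]
Then $a+\sum_{j\in S}x_j=c_Sb_S$ for some $b_S\in1+\fra$. From (\ref{EqnPoly}) and (\ref{EqnMult}), we obtain
\[
h_{\frb,i}(a)=\sum_{S\neq\emptyset}(-1)^{|S|+1}h_{A,i}(c_S)\,h_{\frb,i}(b_S).
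\]
If $|a|_\infty>\max_{x\in\Omega}|x|_\infty$, then $|b_S|_\infty=|a|_\infty/|c_S|_\infty<|a|_\infty$. Since bounded subsets of $1+\fra$ are finite, the claim follows by induction on $|a|_\infty$.

Now let $\frb$ run over representatives of the ray class group of $A$ modulo $\frd$, which is finite. Every prime $v\nmid\frd\wp$ equals $a\frb$ for one of these $\frb$ and some $a\in1+\frd\frb^{-1}$. Then
\[
T_{v,i}=U_{\omega_i(a)}^{-1}h_{\frb,i}(a).
\]
The group $T(K_\wp)/\Theta$ is finitely generated, and only finitely many generators of $\cH$ belong to places dividing $\frd$. Hence the image of $\cH[T(K_\wp)]$ lies in a finitely generated $\Lambda$-subalgebra, which is therefore dense.
\end{proof}

\section{Hida families through eigenforms}\label{SecFamily}

All our constructions commute with finite extensions of $\cO$, and we enlarge $E$ when necessary. A \emph{point} of $\bT$ is a continuous $\cO$-algebra homomorphism $x:\bT\to\cO$, defined after such an enlargement. By Theorem \ref{ThmIsom}, it determines a continuous character
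\[
\kappa_x:T(K_\wp)\to\cO^\times,\qquad\delta\mapsto x(U_\delta).
\]
We call $\kappa_x|_\Theta$ the weight of $x$.

Suppose that $E\supseteq K_\wp$. A \emph{classical weight} is a character $\kappa(\diag(u_j))=\prod_ju_j^{k_j}$ with integers $k_1\geq\cdots\geq k_n$. Let $L_\kappa$ be the base change to $\cO$ of the irreducible algebraic representation of $G$ over $\bF_p$ with lowest weight $\kappa^{-1}$. We let $z$ act on it by $\kappa(z)z$, so that $e$ is defined on $C(I_1,L_\kappa)$. A point is \emph{classical ordinary} if it is an eigensystem in some $eC(I_1,L_\kappa)$.

If instead $E\supseteq\bQ_p$, a classical weight is a character of $\Theta$ of finite order, and a point is classical ordinary if it is an eigensystem in some $eC(I_r,\cO)$.

\begin{thm}\label{ThmFamily}
\begin{enumerate}
\item\label{FamPoint} Let $J_\wp$ be any compact open subgroup and let $V$ be a continuous finite dimensional representation of $J_\wp$ over $E$. Every eigensystem of $\cH$ in $C(J_\wp,V)$ extends uniquely to a point of $\bT$. In particular, it lies on a Hida family.
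\item\label{FamForm} For every point $x$, there exists $f\in\varprojlim_s\pi_s^\ord$, nonzero modulo $\frem$, on which $\cH$ acts by $x$ and $T(K_\wp)$ acts by $\kappa_x$. There are at most $\rho$ points of any given weight.
\item\label{FamOnto} Every Hida family surjects onto $\Spec\Lambda$ and has a point of every continuous weight $\Theta\to\cO^\times$.
\item\label{FamDense} Every point of classical weight is classical ordinary. Such points are Zariski dense in every Hida family.
\end{enumerate}
\end{thm}
\begin{proof}
(\ref{FamPoint}) After shrinking $J_\wp$, we may assume that it is pro-$p$. Choose a stable lattice $L\subseteq V$. By Corollary \ref{CorFree} (\ref{FreeExact}), the module $C(J_\wp,L)$ is a lattice in $C(J_\wp,V)$ whose reduction modulo $\frem^s$ is $C(J_\wp,L/\frem^sL)$. If $J'\subseteq J_\wp$ is an open subgroup acting trivially on $L/\frem^sL$, this reduction embeds $\cH$-linearly into $\pi_s^{J'}\otimes_\cO L$. Hence the action of $\cH$ on $C(J_\wp,L)$ extends continuously to $\bT$. Uniqueness holds because the image of $\cH$ is dense.

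(\ref{FamForm}) The $\bT$-module $\cM$ is finitely generated and faithful, so its support is $\Spec\bT$. Thus $\cM\otimes_{\bT,x}E\neq0$. This is a quotient of the $\rho$-dimensional space $\cM\otimes_{\Lambda,x}E$, which gives the bound on the number of points. It also shows that the finitely generated $\cO$-module $\cM\otimes_{\bT,x}\cO$ has $\cO$ as a quotient. The resulting surjection $\cM\to\cO$ is $\Lambda$-linear, hence continuous. By the definition of $\cM$, its reduction modulo $\frem^s$ is an element $f_s\in e\pi_s^{I_r}$ for some $r$. The sequence $f=(f_s)_s$ has the required properties.

(\ref{FamOnto}) Let $\frqq$ be a minimal prime of $\bT$. Its elements are zero divisors, so Theorem \ref{ThmFinite} shows that $\Lambda\to\bT/\frqq$ is injective and integral. Hence it is surjective on spectra. Given a continuous weight $\kappa$, choose a prime of $\bT$ containing $\frqq$ and lying over the kernel of $\kappa:\Lambda\to\cO$. It belongs to the support of $\cM\otimes_{\Lambda,\kappa}\cO$, a finite free $\cO$-module on which $\bT$ acts continuously. So it defines a point of weight $\kappa$.

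(\ref{FamDense}) Let $x$ have classical weight $\kappa$ and take $f$ as in (\ref{FamForm}). If $E\supseteq\bQ_p$, then $\kappa$ is trivial on some $\Theta_r$, and $f\in eC(I_r,\cO)$ by Lemma \ref{LemControl}.

Suppose $E\supseteq K_\wp$. The projection onto the lowest weight line
\[
L_\kappa/\frem^sL_\kappa\to R_s(\kappa^{-1})
\]
is equivariant for $I_{1,s}$, which acts on the target through its diagonal entries. It is also equivariant for $z$, which acts trivially on the target. On its kernel, the action of $z$ is divisible by $\varpi_\wp$. By Lemma \ref{LemControl} and the exactness of $C(I_{1,s},-)$, we obtain $\cH$-linear isomorphisms
\[
eC(I_1,L_\kappa/\frem^sL_\kappa)=eC(I_{1,s},L_\kappa/\frem^sL_\kappa)\simeq eC(I_{1,s},R_s(\kappa^{-1})).
\]
Again by Lemma \ref{LemControl}, the last module is the $\kappa$-eigenspace of $\Theta$ in $\pi_s^\ord$. Passing to the limit over $s$, we see that $f$ comes from an eigenvector in $eC(I_1,L_\kappa)$.

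It remains to prove density. No nonzero element of $\Lambda$ vanishes at all classical weights. In characteristic zero, this follows from Fourier inversion on the groups $\Theta/\Theta_r$. In characteristic $p$, the classical weights span an algebra of continuous functions $\Theta\to E$ which contains the constants and separates points. Such an algebra is dense \cite{Kap}, so no nonzero measure kills it. Now any nonzero $\theta\in\bT/\frqq$ divides a nonzero $\theta_0\in\Lambda$, because $\bT/\frqq$ is a domain integral over $\Lambda$. Choose a classical weight at which $\theta_0$ does not vanish. By (\ref{FamOnto}), the family has a point of this weight, and $\theta$ does not vanish there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmIntroDMF}]
Let $n=2$ and $A=\bF_q[t]$. Let $J^\wp J_\wp$ be the group of elements of $\prod_vG(A_v)$ which are congruent to $\left(\begin{smallmatrix}1&*\\0&*\end{smallmatrix}\right)$ modulo $\frn\wp^r$. For $Q\neq\wp$, put
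\[
T'_Q=[J_Q\diag(1,Q^{-1})J_Q].
\]
We include $T'_Q$ in $\cH$ when $Q\mid\frn$. For the other $Q$, we have $T'_Q=T_{Q,1}T_{Q,2}^{-1}\in\bT$.

Write $\Gamma=\Gamma_1(\frn\wp^r)$ and $\Gamma\diag(1,Q)\Gamma=\coprod_j\Gamma\xi_j$. The residue map identifies $S_k(\Gamma)$ with the $\Gamma$-invariant harmonic cocycles with values in the dual $V_k$ of the $(k-2)$nd symmetric power, and $T_Q$ with $\sum_j\xi_j^{-1}$; see \cite{Tei} and \cite[\S\S2--3]{Hat3}. By Proposition \ref{PropProj}, this space is defined over $K$ and commutes with extension of scalars. So $(\lambda_Q)_Q$ occurs in $Z(V_k(E))^\Gamma$ for a suitable $E$.

The group $\diag(1,\bF_q^\times)$ commutes with the Hecke operators, so we may choose an eigenvector on which it acts by $\det^{-m}$ for some integer $m$. Since $G(\bA_f)=G(K)J^\wp J_\wp$, this eigenvector is the value at $1$ of a unique element of $C(J_\wp,V_k(E)\otimes\det^m)$. The elements $\xi_j^{-1}$ represent the cosets in $T'_Q$ and lie in $J_v$ for $v\neq Q$. Hence $T'_Q$ acts on this element by $Q^{-m}\lambda_Q$. We may also assume that it is an eigenvector for the central operators $T_{Q,2}$.

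Theorem \ref{ThmFamily} now gives a point $x$ and an ordinary eigenvector $f=(f_s)_s$ with $T'_Qf=Q^{-m}\lambda_Qf$. Put
\[
c=f(1),\qquad\kappa_2(u)=\kappa_x(\diag(1,u)).
\]
Choose $r(s)$ such that $f_s$ is fixed by $I_{r(s)}$. Then $c\bmod\frem^s$ is invariant under $\Gamma_1(\frn\wp^{r(s)})$. By strong approximation, we have
\[
G(\bA_f)=G(K)\,J^\wp\diag(1,A_\wp^\times)\,I_{r(1)},
\]
and thus $f_1\neq0$ implies $c\neq0$.

Take the representatives $\xi_j$ for the level $\frn\wp^{r(s)}$. If $Q\neq\wp$, their components at $\wp$ lie in $\diag(1,Q)I_{r(s)}$. Therefore
\[
f_s(1)|T_Q=\sum_jf_s(\xi_j^{-1})=\kappa_2(Q)^{-1}(T'_Qf_s)(1).
\]
If $Q=\wp$, we may take $\xi_j^{-1}=\left(\begin{smallmatrix}1&-\beta\\0&1\end{smallmatrix}\right)\diag(1,\wp^{-1})$, with $\beta$ running over representatives of $A/\wp A$. This gives $c|U_\wp=\kappa_2(\wp)^{-1}c$. The theorem follows with $\chi(u)=u^m\kappa_2(u)$ and $\alpha=\kappa_2(\wp)^{-1}$.
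\end{proof}

\begin{cor}\label{CorLevelOne}
Let $A=\bF_q[t]$, $\wp=(t)$ and $J_v=G(A_v)$ for all $v\neq\wp$. Then, for every $n\geq2$, the map $\Lambda\to\bT$ is an isomorphism.
\end{cor}
\begin{proof}
We have $G(\bA_f)=G(K)J^\wp I_1$, and $\Gamma=G(K)\cap J^\wp I_1$ is the group of matrices in $\mathit{SL}_n(A)$ which are upper unipotent modulo $t$. By the Birkhoff decomposition for the twin building of $\mathit{SL}_n(\bF_q[t,t^{-1}])$ \cite[Chapters 6 and 8]{AB}, the standard apartment is a fundamental domain for $\Gamma$ on $\cX$. Its chambers are indexed by the elements $w$ of the affine Weyl group so that the stabilizer of $w$ has order $q^{\mathrm{length}(w)}$. Thus exactly one simplex of the apartment has trivial stabilizer, and it is a chamber.

The proof of Proposition \ref{PropProj} now gives $P=\bZ[\Gamma]$, so $C(I_1,\cO)$ has rank one and $\rho\leq1$. Theorem \ref{ThmFaithful} applied to the identity shows $\rho\neq0$. Hence $\Lambda\subseteq\bT\subseteq M_1(\Lambda)$.
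\end{proof}

\begin{rmk}
There is no conflict with the constancy theorem of \cite{Hat3}. In characteristic $p$, the ring $E[\Theta/\Theta_r]$ is local, so raising the level at $\wp$ adds only nilpotent thickenings of the ordinary eigensystems. In the limit these thickenings fill the Hida families, and all other eigensystems appear as points of them.
\end{rmk}

\begin{rmk}
Let $E\supseteq\bQ_p$. A cuspidal automorphic representation of $\GL_n(\bA)$ which is Steinberg at $\infty$ and has a nonzero $J^\wp$-fixed vector contributes to some $C(J_\wp,E)$, after enlarging $E$. By Theorem \ref{ThmFamily}, it lies on a Hida family of tame level $J^\wp$, even if it is supercuspidal at $\wp$. Over $\bQ$, it is the analogue of Proposition \ref{PropNilp} that removes the method: the quotient $\bQ\backslash\bA_\bQ$ is connected, so it has no nonconstant locally constant functions to integrate against.
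\end{rmk}

\end{document}
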